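\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Zeros not shared with Dirichlet $L$-functions]{A positive proportion of the zeros of a $\mathrm{GL}(n)$ $L$-function are not zeros of a given Dirichlet $L$-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a unitary cuspidal automorphic representation of $\mathrm{GL}(n)$ over $\mathbb Q$, where $n\geq 2$. We prove unconditionally that a positive proportion of the zeros of $L(s,\pi)$ are not zeros of the Riemann zeta function. More generally, any non-zero linear combination of Dirichlet $L$-functions is non-zero at $\gg H\log T$ distinct zeros of $L(s,\pi)$ with ordinates in $(T,T+H]$, whenever $T^{2/3+\varepsilon}\leq H\leq T$. This is the correct order of magnitude. The best previous bound, due to Banks, was $\gg HT^{-1/2}$ in longer intervals. The result also holds for the Dedekind zeta function of any number field other than $\mathbb Q$. We count the zeros through the rank of a weighted version of Weil's form, which requires no information on their real parts or multiplicities.
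\end{abstract}

\maketitle

\section{Introduction}

The $L$-functions of two different cuspidal automorphic representations are expected to have at most finitely many non-trivial zeros in common. This conjecture is far out of reach, and a basic problem is to show that at least a positive proportion of the zeros of one $L$-function are not zeros of the other.

Throughout, $F$ denotes an $L$-function of degree $n\geq 2$ of one of two types. It is either $L(s,\pi)$, for a cuspidal automorphic representation $\pi$ of $\mathrm{GL}(n)$ over $\mathbb Q$ with unitary central character, or the Dedekind zeta function of a number field of degree $n$. We write $\rho=\beta+i\gamma$ for a zero of $F$ and $m_\rho$ for its multiplicity. If $\sqrt T\leq H\leq T$, then
\begin{equation}\label{Eq:Total}
\sum_{T<\gamma\leq T+H}m_\rho\sim\frac{n}{2\pi}H\log T
\end{equation}
as $T\to\infty$. Given a second function $G$, we put
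$$
N_{F,G}(T,H):=\big|\{\rho:\ T<\gamma\leq T+H,\ G(\rho)\neq0\}\big|.
$$

Much of the earlier work compares zeros together with their multiplicities. Fujii \cite{Fu76} showed that two primitive Dirichlet $L$-functions to the same modulus have different orders of vanishing at a positive proportion of their zeros. Murty and Murty \cite{MM94} proved that the multisets of zeros up to height $T$ of two different functions in the Selberg class cannot differ by only $o(T)$ elements. Bombieri and Perelli \cite{BP98} obtained a positive proportion under hypotheses that include a zero density estimate near the critical line.

Such comparisons do not tell us that $G$ is non-zero at any zero of $F$. For instance, $F$ has $n$ times as many zeros as $\zeta(s)$, but so does $\zeta(s)^n$. Very recently Banks \cite{Ba26}, following his work with Loftus \cite{BL26} in degree one, ruled out the possibility that every zero of $L(s,\pi)$ is a zero of a Dirichlet $L$-function. He proved that a non-trivial linear combination of primitive Dirichlet $L$-functions is non-zero at $\gg HT^{-1/2}$ zeros of $L(s,\pi)$, counted with multiplicity, in a window of length $H$ at height $T$, provided that $Te^{-C\sqrt{\log T}}\leq H\leq T/\log T$.

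Our purpose is to obtain a positive proportion. We consider functions
\begin{equation}\label{Eq:G}
G(s)=\sum_{j=1}^kP_j(s)L(s,\chi_j),
\end{equation}
where $\chi_1,\dots,\chi_k$ are distinct primitive Dirichlet characters (the trivial character is allowed) and $P_1,\dots,P_k$ are non-zero Dirichlet polynomials.

\begin{thm}\label{Thm:Main}
Let $0<\varepsilon<1/3$ and $k\geq1$. There is a constant $c(\varepsilon,k)>0$ such that, for every $F$ as above and every $G$ of the form \eqref{Eq:G},
$$
N_{F,G}(T,H)\geq c(\varepsilon,k)\,H\log T
$$
whenever $T\geq T_0(F,G,\varepsilon)$ and $T^{2/3+\varepsilon}\leq H\leq T$. In particular, a positive proportion of the zeros of $F$ are not zeros of $G$.
\end{thm}

\begin{rem}
By \eqref{Eq:Total}, the order $H\log T$ is best possible. The theorem shows, for example, that a positive proportion of the zeros of the $L$-function of Ramanujan's cusp form, or of its symmetric square, are not zeros of $\zeta(s)$. Moreover, every non-zero Dirichlet series with periodic coefficients has the form \eqref{Eq:G}: one sorts the integers by their greatest common divisor with the period and expands in characters. Thus the theorem also applies to Hurwitz zeta functions with rational parameter. Our constant is small and we have not computed it. We prove nothing about the reverse problem, raised in \cite{Ba26}, of the non-vanishing of $L(s,\pi)$ at the zeros of $L(s,\chi)$.
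\end{rem}

Let us compare our argument with that of Banks. He evaluates the first moment of $x^\rho G(\rho)$ and bounds each term by the convexity estimate. To pass from a first moment to a positive proportion one would normally use a mollified second moment. This is problematic here, because for general $\pi$ with $n\geq3$ we do not even know that a positive proportion of the zeros lie near the critical line.

Instead, we build a kernel to which each zero with $G(\rho)\neq0$ contributes rank at most one, wherever it lies, and we bound the rank from below. The use of the rank and the second moment of Weil's form to count zeros is due to Claude, in the paper of Alp\"oge and Furman \cite{AF26} on simple critical zeros of $\zeta(s)$. Lamzouri \cite{La26} gave a Hilbert space version of that argument based on Bessel's inequality, which we use in Section~2. Once the weights $G(\rho)$ are inserted, the main difficulty is to show that the kernel does not vanish. We prove that the Rankin--Selberg estimate makes the sums over primes in the explicit formula too small to cancel the archimedean term. To handle linear combinations we restrict to the set where one Euler product dominates, as Bombieri and Hejhal \cite{BH95} did.

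\section{The key proposition}

If $G$ vanished at all the zeros of $F$, then every sum of the form
\begin{equation}\label{Eq:Form}
\sum_\rho m_\rho G(\rho)f(\rho)\tilde f(\rho)
\end{equation}
would be zero. If $G$ vanishes at most of the zeros, the sum need not be small, since a few zeros far from the critical line may dominate it. However, it still has small rank as a bilinear form in $f$ and $\tilde f$. We exploit this through the classical inequality between rank, trace and Hilbert--Schmidt norm, which requires no symmetry or positivity.

\begin{pro}\label{Pro:Key}
Let $\mathcal Z$ be a finite set and let $\Omega\subset\R$ have finite positive measure $|\Omega|$. Let $u_z,v_z\in L^2(\Omega)$ for $z\in\mathcal Z$, and put $K(x,x'):=\sum_{z\in\mathcal Z}u_z(x)v_z(x')$. Then
\begin{equation}\label{Eq:Rank}
\Big|\int_\Omega K(x,x)\,dx\Big|^2\leq|\mathcal Z|\int_\Omega\int_\Omega|K(x,x')|^2\,dx\,dx'.
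\end{equation}
In particular, if $C,\ell>0$ are such that
$$
K(x,x)=1\quad\text{and}\quad|K(x,x')|\leq\frac{C}{1+\ell|x-x'|}\qquad(x,x'\in\Omega),
$$
then $|\mathcal Z|\geq\ell|\Omega|/(2C^2)$.
\end{pro}

\begin{proof}
We use Bessel's inequality as in \cite[Proposition 2.1]{La26}. Let $\psi_1,\dots,\psi_d$ be an orthonormal basis of the span of the $u_z$, so that $d\leq|\mathcal Z|$. The functions $\psi_j(x)\overline{\psi_j(x')}$ are orthonormal in $L^2(\Omega^2)$, and the corresponding coefficients of $K$ are
$$
\alpha_j=\sum_{z\in\mathcal Z}\Big(\int_\Omega u_z\overline{\psi_j}\Big)\Big(\int_\Omega\psi_jv_z\Big).
$$
Expanding $u_z$ in this basis gives $\sum_j\alpha_j=\int_\Omega K(x,x)\,dx$. Hence \eqref{Eq:Rank} follows from $|\sum_j\alpha_j|^2\leq d\sum_j|\alpha_j|^2$ and Bessel's inequality. Under the additional hypotheses, the left side of \eqref{Eq:Rank} equals $|\Omega|^2$ and the double integral is at most $2C^2|\Omega|/\ell$.
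\end{proof}

\begin{rem}
The freedom to choose $\Omega$ is essential. The size of $G(1/2+ix)$ varies greatly with $x$, and we shall control our kernel only for a positive proportion of the values of $x$.
\end{rem}

\section{Proof of Theorem \ref{Thm:Main}}

We first state the facts about $F$ that we need. For $\sigma>1$, where $s=\sigma+it$, we have
\begin{equation}\label{Eq:LRS}
-\frac{F'}{F}(s)=\sum_{m\geq1}\frac{\Lambda(m)a(m)}{m^s},\qquad|a(m)|\leq nm^{1/2-\delta},\quad\delta:=\frac1{n^2+1}.
\end{equation}
Moreover, there is a constant $r$ such that
\begin{equation}\label{Eq:RS}
\sum_{m\leq Z}\frac{\Lambda(m)|a(m)|^2}{m}=(r+o(1))\log Z\quad(Z\to\infty),\qquad r\leq\frac{n^2}{2}.
\end{equation}
For $L(s,\pi)$, the bound in \eqref{Eq:LRS} is proved in \cite{LRS99,MS04}, and \eqref{Eq:RS} holds with $r=1$ by the prime number theorem for $L(s,\pi\times\tilde\pi)$; see \cite{LY07} and \cite[\S2]{Ba26}. For a Dedekind zeta function we have $0\leq a(m)\leq n$, and $a(p)$ has mean value $1$. The Chebotarev density theorem then gives \eqref{Eq:RS} with $r\leq n$.

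We also use the standard consequences of the functional equation (see \cite[Chapter 5]{IK04}). For large $t$, the zeros at height $t$ satisfy $0\leq\beta\leq1$, and $O_F(\log t)$ of them have ordinate in $[t,t+1]$. This interval contains a height at which $F'/F\ll_F(\log t)^2$ across any fixed vertical strip. In such a strip, for large $t$,
\begin{equation}\label{Eq:FE}
\frac{F'}{F}(s)=-Y(s)-\overline{\frac{F'}{F}(1-\bar s)},\qquad L(s,\chi_j)=X_j(s)L(1-s,\overline{\chi_j}).
\end{equation}
Here $Y$ and $X_j$ are holomorphic, $|X_j(1/2+it)|=1$, and
$$
Y(s)=n\log t+O_F(1),\qquad X_j(s)\ll_Gt^{1/2-\sigma},\qquad\frac{X_j'}{X_j}(s)=-\log t+O_G(1).
$$

Let $0<\eta\leq\varepsilon/10$ be a small constant, which will be chosen in terms of $\varepsilon$ only. Put
$$
\LL:=\log T,\quad y:=T^\eta,\quad\ell:=\log y,\quad s_x:=\tfrac12+ix,\quad I:=[T+\tfrac H4,\,T+\tfrac{3H}4],
$$
and write $\langle f\rangle:=|I|^{-1}\int_If(x)\,dx$. We always assume that $T$ is large in terms of $F$, $G$ and $\eta$. Unless stated otherwise, implied constants depend only on $\eta$ and $k$. Terms $o(1)$ tend to zero as $T\to\infty$ with $F,G,\eta$ fixed, uniformly in the other variables.

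Fix a smooth, even, non-negative function $w\not\equiv0$ supported in $[-1/2,1/2]$. Let $\theta:=w*w$ and $W(z):=\int w(v)e^{vz}\,dv$. Then $\theta$ is even and supported in $[-1,1]$, $\theta(0)>0$, and
\begin{equation}\label{Eq:Inversion}
\frac1{2\pi}\int_\R W(iv)^2e^{-iuv}\,dv=\theta(u).
\end{equation}
Our test functions are $f_x(s):=T^{(s-s_x)/3}W(\ell(s-s_x))$. Integration by parts gives, for every $A>0$,
\begin{equation}\label{Eq:Decay}
f_x(s)\ll_AT^{(\sigma-1/2)/3}\,y^{|\sigma-1/2|/2}\,(1+\ell|t-x|)^{-A}.
\end{equation}
Following \eqref{Eq:Form}, we define
$$
B(x,x'):=\frac{\ell}{n\LL}\sum_{T<\gamma\leq T+H}m_\rho G(\rho)f_x(\rho)f_{x'}(\rho)=\sum_{j=1}^kB_j(x,x'),
$$
where $B_j$ is the contribution of the $j$th term of \eqref{Eq:G}.

To describe this kernel we need several Dirichlet polynomials. Fix a smooth compactly supported function $g:\R\to[0,1]$ which equals $1$ on $[0,2/3+2\eta]$ and vanishes on $[2/3+3\eta,\infty)$. For $\lambda\in\{1/3,2/3\}$ let
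\begin{align*}
S(x)&:=\frac1{n\LL}\sum_{m\leq T^{2/3}y^2}\frac{\Lambda(m)a(m)}{m^{s_x}},\qquad
A_j(x):=\sum_m\frac{\chi_j(m)}{m^{s_x}}\,g\Big(\frac{\log m}{\LL}\Big),\\
U(x)&:=\sum_m\frac{\chi_1(m)}{m^{s_x}}\,\theta\Big(\frac{\log(m/T^{1/3})}{\ell}\Big),\\
V_\lambda(x)&:=\frac1{n\LL}\sum_{d,m}\frac{\Lambda(d)a(d)\chi_1(m)}{(dm)^{s_x}}\,\theta\Big(\frac{\log(dm/T^{\lambda})}{\ell}\Big).
\end{align*}
We also put
$$
R_j(x):=\int_\R\big(1+|S(x+v/\ell)|\big)\,|A_j(x+v/\ell)|\,\frac{dv}{(1+|v|)^{20}}.
$$

\begin{lem}\label{Lem:Explicit}
For $x,x'\in I$ and $1\leq j\leq k$ we have
\begin{equation}\label{Eq:Off}
B_j(x,x')\ll\frac{(|P_j(s_x)|+o(1))R_j(x)+T^{-1}}{1+\ell|x-x'|},
\end{equation}
and
\begin{equation}\label{Eq:Diag}
|B_1(x,x)|\geq|P_1(s_x)|\big(|U(x)|-|V_{1/3}(x)|-|V_{2/3}(x)|\big)-o(1)R_1(x)-T^{-1}.
\end{equation}
\end{lem}

\begin{proof}
In the error terms of this proof, constants may depend on $F$ and $G$. Choose heights $T_1\in[T,T+1]$ and $T_2\in[T+H-1,T+H]$ at which $F'/F\ll\LL^2$, and put $\sigma_0:=4+10/\eta$. We integrate
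$$
\frac{F'}{F}(s)L(s,\chi_j)P_j(s)f_x(s)f_{x'}(s)
$$
around the rectangle $|\sigma-1/2|\leq\sigma_0$, $T_1\leq t\leq T_2$. By \eqref{Eq:Decay}, the horizontal sides and the zeros omitted at the two ends contribute $O(T^{-5})$.

On the right side we replace $-F'/F$ and $L(s,\chi_j)$ by the truncated series that define $n\LL S$ and $A_j$. This changes only those coefficients of their product with index greater than $T^{2/3}y^2$. By \eqref{Eq:LRS} and \eqref{Eq:Decay}, the resulting error is
$$
\ll T\,(T^{2/3}y^2)^{2-\sigma_0}(T^{2/3}y)^{\sigma_0}=T^{7/3-10}.
$$
On the left side we apply \eqref{Eq:FE} and truncate the two series in $1-s$ in the same way. The error is smaller, since there $X_jf_xf_{x'}\ll(T^{1/3}y)^{\sigma_0}$. The truncated integrands are holomorphic, so we may move both sides to the critical line. This gives
\begin{equation}\label{Eq:Explicit}
B_j(x,x')=\frac{\ell}{2\pi}\int_{T_1}^{T_2}\Psi_j(t)P_j(s_t)f_x(s_t)f_{x'}(s_t)\,dt+O(T^{-4}),
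\end{equation}
where
$$
\Psi_j(t):=X_j(s_t)\Big(\frac{Y(s_t)}{n\LL}-\overline{S(t)}\Big)\overline{A_j(t)}-S(t)A_j(t).
$$
Write $t=x+v/\ell$. We have $|\Psi_j|\leq2(1+|S|)|A_j|$ and $P_j(s_t)=P_j(s_x)+O(|v|/\ell)$. By \eqref{Eq:Decay} we also have, with an absolute constant,
$$
f_x(s_t)f_{x'}(s_t)\ll(1+|v|)^{-21}(1+\ell|x-x'|)^{-1}.
$$
Since $1+\ell|x-x'|\leq T^2$, this proves \eqref{Eq:Off}.

Now take $j=1$ and $x'=x$. In \eqref{Eq:Explicit} we replace $P_1(s_t)$ by $P_1(s_x)$, $Y(s_t)/(n\LL)$ by $1$, and $X_1(s_t)$ by $X_1(s_x)T^{-i(t-x)}$. Each factor changes by $O((1+|v|)/\ell)$, so the total error is $o(1)R_1(x)$. We then extend the integral to $\R$, with a negligible error, and integrate term by term using \eqref{Eq:Inversion}. Since $f_x(s_t)^2=T^{2i(t-x)/3}W(iv)^2$ and $\theta$ is even, the result is
$$
P_1(s_x)\Big(X_1(s_x)\big(\overline{U(x)}-\overline{V_{1/3}(x)}\big)-V_{2/3}(x)\Big).
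$$
The truncations in $S$ and $A_1$ have no effect here, because only indices up to $T^{2/3}y$ survive. This proves \eqref{Eq:Diag}.
\end{proof}

We shall compare $U$ with $V_{1/3}$ and $V_{2/3}$ in mean square. Let $\omega(p)$, for $p$ prime, be independent random variables uniformly distributed on the unit circle, and extend $\omega$ completely multiplicatively. To a Dirichlet polynomial $D(x)=\sum d(m)m^{-ix}$ we associate $D^\omega:=\sum d(m)\omega(m)$. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable, so that $\|D^\omega\|_2^2=\sum|d(m)|^2$. Since $T^{2/3}y^5\leq HT^{-\varepsilon/2}$, the mean value theorem of Montgomery and Vaughan \cite{MV74} takes the following form after polarization.

\begin{lem}\label{Lem:MV}
If $D_1$ and $D_2$ have length at most $T^{2/3}y^5$, then
$$
\langle D_1\overline{D_2}\rangle=\E\big(D_1^\omega\overline{D_2^\omega}\big)+O\big(T^{-\varepsilon/2}\|D_1^\omega\|_2\|D_2^\omega\|_2\big).
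$$
\end{lem}

Next we define the set on which $L(s,\chi_1)$ dominates. Put
$$
z:=\exp\big(\LL/(\log\LL)^3\big),\qquad Q_j(x):=\sum_{p\leq z}\frac{\chi_j(p)}{p^{s_x}}.
$$
Let $E$ be the set of $x\in I$ such that $|Q_j(x)|\leq\log\LL$ for all $j$, and
$$
\re\big(Q_1(x)-Q_j(x)\big)\geq(\log\LL)^{1/4}\qquad(2\leq j\leq k).
$$
We call an integer \emph{rough} if it has no prime factor $p\leq z$.

\begin{lem}\label{Lem:Rough}
If $D$ has length at most $T^{2/3}y^4$ and its coefficients are supported on rough integers, then $\langle1_E|D|^2\rangle=(1/k+o(1))\|D^\omega\|_2^2$.
\end{lem}

\begin{proof}
We may assume that $\|D^\omega\|_2=1$. Let $\Pi_1,\Pi_2$ be fixed monomials in the variables $Q_j/\sqrt{\log\LL}$. Since $D^\omega$ is independent of the $Q_j^\omega$, Lemma \ref{Lem:MV} applied to $D\Pi_1$ and $D\Pi_2$ gives
$$
\langle|D|^2\Pi_1\overline{\Pi_2}\rangle=\E\big(\Pi_1^\omega\overline{\Pi_2^\omega}\big)+o(1).
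$$
We have $\sum_{p\leq z}\chi_i(p)\overline{\chi_j}(p)/p=(1_{i=j}+o(1))\log\LL$. By the central limit theorem, the vector $(Q_j^\omega/\sqrt{\log\LL})_{j\leq k}$ therefore converges to a vector of independent standard complex Gaussians. Its moments converge too, in view of the inequality
\begin{equation}\label{Eq:Moments}
\E\Big|\sum_pc_p\,\omega(p)\Big|^{2h}\leq h!\Big(\sum_p|c_p|^2\Big)^h.
\end{equation}
By the method of moments, $(Q_j(x)/\sqrt{\log\LL})_{j\leq k}$ has the same limiting distribution under the measure $|D(x)|^2dx/|I|$ on $I$. This holds along any sequence of choices of $T\to\infty$, $H$ and $D$. Thus the measure of $E$ tends to the probability that the first Gaussian has the largest real part, which is $1/k$.
\end{proof}

We normalize all our polynomials by the mollifier
$$
M(x):=\sum_{h\leq y}\frac{\mu(h)\chi_1(h)}{h^{s_x}}\,\theta\Big(\frac{\log h}{\ell}\Big).
$$
As in \cite{GT08}, we handle its smooth sieve weights by Fourier inversion. We shall use the following consequence of Mertens' estimates, which is uniform for $b\geq0$ and $Z\geq2$:
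\begin{equation}\label{Eq:Mertens}
\sum_{p\leq Z}\frac{\min(1,b\log p)^2}{p}\leq\log(2+b\log Z)+O(1).
\end{equation}

\begin{lem}\label{Lem:Upper}
We have $\langle|UM|^4\rangle\ll1$ and $\langle R_1|M|\rangle\ll1$. For $2\leq j\leq k$ we have $\langle1_ER_j|M|\rangle=o(1)$.
\end{lem}

\begin{proof}
Write $A_{j,v}(x):=A_j(x+v/\ell)$, and for real $\alpha$ let
$$
Z_j(\alpha):=\prod_{p\leq T}\Big(1-\frac{\chi_j(p)\omega(p)}{p^{1/2+i\alpha}}\Big)^{-1}.
$$
The weights in $A_j$, $U$ and $M$ are fixed smooth functions of $\log m/\LL$ with compact support in $(-\infty,1)$. By Fourier inversion, $A_{j,v}^\omega M^\omega$ is thus the integral of
$$
Z_j(\alpha)/Z_1(\alpha'),\qquad\alpha=v/\ell+\xi/\LL,\quad\alpha'=\xi'/\LL,
$$
against a fixed Schwartz function of $(\xi,\xi')\in\R^2$. The same holds for $U^\omega M^\omega$, with $j=1$ and $v=0$.

This ratio is a product of independent factors, and so is its product with $\exp(Q_1^\omega-Q_j^\omega)$. The factor at $p$ is a power series $1+c_p\omega(p)p^{-1/2}+\cdots$ in $\omega(p)p^{-1/2}$ with uniformly bounded coefficients. By Parseval's identity its fourth absolute moment is $1+4|c_p|^2/p+O(p^{-2})$. Hence the whole product has $L^4$ norm $\ll\exp(\sum_{p\leq T}|c_p|^2/p)$.

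For the ratio itself we have $c_p=\chi_j(p)p^{-i\alpha}-\chi_1(p)p^{-i\alpha'}$, so $|c_p|\leq2$. If $j=1$ then $|c_p|\leq2\min(1,|\alpha-\alpha'|\log p)$. If the exponential is included, then for $p\leq z$ we have instead
$$
|c_p|=\big|\chi_j(p)(p^{-i\alpha}-1)-\chi_1(p)(p^{-i\alpha'}-1)\big|\leq4\min\big(1,(|\alpha|+|\alpha'|)\log p\big).
$$
By \eqref{Eq:Mertens} and Minkowski's inequality we obtain
\begin{gather}
\|U^\omega M^\omega\|_4\ll1,\qquad\|A_{1,v}^\omega M^\omega\|_4\ll(1+|v|)^4,\qquad\|A_{j,v}^\omega M^\omega\|_4\ll\LL^4,\label{Eq:Model1}\\
\|A_{j,v}^\omega M^\omega\exp(Q_1^\omega-Q_j^\omega)\|_4\ll(1+|v|)^{16}(\LL/\log z)^4.\label{Eq:Model2}
\end{gather}
The polynomials $(UM)^2$ and $A_{j,v}M$ have length at most $T^{2/3}y^4$, so Lemma \ref{Lem:MV} applies to them. This proves the first assertion. Lemma \ref{Lem:MV} and \eqref{Eq:RS} also give $\langle|S(\cdot+v/\ell)|^2\rangle\ll1$ uniformly in $v$, and the second assertion follows from the Cauchy--Schwarz inequality.

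For $j\geq2$ we truncate the exponential, as in \cite{RS17}. Let $J:=\lfloor(\log\LL)^2\rfloor$ and $\mathcal N:=\sum_{h=0}^J(Q_1-Q_j)^h/h!$. This is a Dirichlet polynomial of length at most $z^J=T^{o(1)}$. By \eqref{Eq:Moments},
$$
\|\mathcal N^\omega-\exp(Q_1^\omega-Q_j^\omega)\|_4\leq\sum_{h>J}\frac{((2h)!)^{1/4}(5\log\LL)^{h/2}}{h!}\ll e^{-J}.
$$
Combining this with \eqref{Eq:Model1}, \eqref{Eq:Model2} and Lemma \ref{Lem:MV}, we find that
$$
\langle|A_{j,v}M\mathcal N|^2\rangle^{1/2}\ll(1+|v|)^{16}(\log\LL)^{12}.
$$
On $E$ we have $|Q_1-Q_j|\leq2\log\LL$, so that $\mathcal N=\exp(Q_1-Q_j)+o(1)$ and hence $|\mathcal N|\geq\frac12\exp((\log\LL)^{1/4})$. The Cauchy--Schwarz inequality now yields
$$
\langle1_ER_j|M|\rangle\ll(\log\LL)^{12}\exp\big(-(\log\LL)^{1/4}\big)=o(1).\qedhere
$$
\end{proof}

In the next lemma the constants matter. This is where the inequality $r\leq n^2/2$ separates $F$ from $\zeta(s)^n$, for which $r=n^2$.

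\begin{lem}\label{Lem:Sharp}
There is a quantity $\kappa=\kappa(T)\asymp1$ such that, for $\lambda\in\{1/3,2/3\}$,
$$
\langle1_E|UM|^2\rangle=\frac{\kappa+o(1)}{k}\qquad\text{and}\qquad\langle1_E|V_\lambda M|^2\rangle\leq\frac1k\Big(\frac{\lambda^2\kappa}{2}+O(\eta)\Big).
$$
The constants implied by $\asymp$ and $O$ are absolute.
\end{lem}

\begin{proof}
Let $q$ be the conductor of $\chi_1$, and define
$$
u_h(v):=\mu(h)\,\theta\Big(\frac{\log h}{\ell}\Big)\theta\Big(v-\frac{\log h}{\ell}\Big),\qquad b(m,v):=\sum_{h\mid m}u_h(v).
$$
Then $u_h(v)=0$ unless $h\leq y$ and $-1\leq v\leq2$. By Fourier inversion there is a rapidly decreasing function $\nu\geq0$, depending only on $\theta$, such that
$$
|b(m,v)|\leq b^*(m):=\int_\R\nu(\xi)\prod_{p\mid m}|1-p^{i\xi/\ell}|\,d\xi.
$$
Put $e_p:=|1-p^{i\xi/\ell}|^2$. By \eqref{Eq:Mertens},
$$
\sum_{m\leq Z}\frac1m\prod_{p\mid m}e_p\leq\prod_{p\leq Z}\Big(1+\frac{e_p}{p-1}\Big)\ll\Big(2+\frac{|\xi|\log Z}{\ell}\Big)^4.
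$$
If we sum only over integers that are not rough, this bound may be multiplied by $\sum_{p\leq z}e_p/(p-1)\ll(\xi\log z/\ell)^2$. Minkowski's inequality therefore gives
\begin{equation}\label{Eq:Sieve}
\sum_{m\leq y^6}\frac{b^*(m)^2}{m}\ll1,\qquad\sum_{m\leq T}\frac{b^*(m)^2}{m}\ll_\eta1,\qquad\sum_{\substack{m\leq T\\m\text{ not rough}}}\frac{b^*(m)^2}{m}=o(1),
\end{equation}
where the first implied constant is absolute.

For $Z>0$ we consider
$$
\Sigma(Z):=\sum_{(m,q)=1}\frac1m\,b\Big(m,\frac{\log(m/Z)}{\ell}\Big)^2,
$$
to which only $Z/y\leq m\leq Zy^2$ contribute. By \eqref{Eq:Sieve}, $\Sigma(Z)$ is bounded by an absolute constant for $Z\leq y^4$. For $Z\geq y^4$ we expand the square and replace the sum over multiples $m$ of $[h,h']$ by an integral. The summand has total variation $O(y/Z)$, and there are at most $y^2$ pairs $h,h'$. Hence $\Sigma(Z)=\kappa+O_q(y^3/Z)$, where
$$
\kappa:=\frac{\phi(q)}{q}\,\ell\int_\R\sum_{(hh',q)=1}\frac{u_h(v)u_{h'}(v)}{[h,h']}\,dv.
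$$
Taking $Z=y^4$ shows that $\kappa\ll1$. On the other hand, by Selberg's minimization of this quadratic form (see \cite[\S6.5]{IK04}), the inner sum is at least
$$
u_1(v)^2\Big(\sum_{\substack{d\leq y\\(d,q)=1}}\frac{\mu(d)^2}{\phi(d)}\Big)^{-1}=(1+o(1))\frac{q}{\phi(q)\ell}\,\theta(0)^2\theta(v)^2.
$$
Thus $\kappa\gg1$, again with an absolute constant.

The coefficient of $m^{-s_x}$ in $UM$ is $\chi_1(m)b(m,\log(m/T^{1/3})/\ell)$. Therefore
$$
\|U^\omega M^\omega\|_2^2=\Sigma(T^{1/3})=\kappa+o(1),
$$
and by \eqref{Eq:Sieve} the integers that are not rough contribute $o(1)$ to this quantity.

Now write $V_\lambda M=\sum_{N\leq T^\lambda y^2}c(N)N^{-s_x}$, so that
$$
c(N)=\frac1{n\LL}\sum_{dm=N}\Lambda(d)a(d)\chi_1(m)\,b\Big(m,\frac{\log(dm/T^\lambda)}{\ell}\Big).
$$
Since $\sum_{d\mid N}\Lambda(d)=\log N\leq(\lambda+2\eta)\LL$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{Eq:Coefficient}
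|c(N)|^2\leq\frac{\lambda+2\eta}{n^2\LL}\sum_{\substack{dm=N\\(m,q)=1}}\Lambda(d)|a(d)|^2\,b\Big(m,\frac{\log(dm/T^\lambda)}{\ell}\Big)^2.
\end{equation}
It follows that
$$
\|V_\lambda^\omega M^\omega\|_2^2\leq\frac{\lambda+2\eta}{n^2\LL}\sum_{d\leq T^\lambda y^2}\frac{\Lambda(d)|a(d)|^2}{d}\,\Sigma(T^\lambda/d).
$$
By \eqref{Eq:RS}, the terms with $d\leq T^\lambda/y^4$ contribute at most $(\kappa+o(1))r\lambda\LL$ to the last sum, and the others contribute $O(r\eta\LL)$. As $r\leq n^2/2$, we conclude that
$$
\|V_\lambda^\omega M^\omega\|_2^2\leq\lambda^2\kappa/2+O(\eta).
$$

We claim that the integers $N$ that are not rough contribute $o(1)$ here as well. For such an $N$, in each term of \eqref{Eq:Coefficient} either $m$ is not rough or $d$ is a power of a prime $p\leq z$. The first case contributes $o(1)$ by \eqref{Eq:RS} and \eqref{Eq:Sieve}. In the second case we use \eqref{Eq:RS} for $d\leq z^{1/\delta}$ and \eqref{Eq:LRS} for larger $d$, which gives
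$$
\sum_{p\leq z}\sum_{i\geq1}\frac{|a(p^i)|^2\log p}{p^i}\ll_F\log z+z^{-2}\sum_{p\leq z}\log p=o(\LL).
$$
Together with the second bound in \eqref{Eq:Sieve}, this proves the claim.

By Lemma \ref{Lem:MV}, each of $UM$ and $V_\lambda M$ thus differs by $o(1)$ in mean square on $I$ from its part supported on rough integers. Applying Lemma \ref{Lem:Rough} to these parts finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
Below, $c_1,c_2,c_3,C_1,C_2$ are positive constants depending only on $\varepsilon$ and $k$. Consider the function
$$
\Xi:=|M|^2\Big(|U|^2-\frac92|V_{1/3}|^2-\frac94|V_{2/3}|^2\Big).
$$
By Lemma \ref{Lem:Sharp},
$$
k\langle1_E\Xi\rangle\geq\Big(1-\frac14-\frac12\Big)\kappa-O(\eta),
$$
with an absolute implied constant. We fix $\eta\leq\varepsilon/10$ small enough that $\langle1_E\Xi\rangle\geq2c_1$ for some $c_1>0$. Let $\Omega_0:=\{x\in E:\Xi(x)\geq c_1\}$. Since $\Xi\leq|UM|^2$, we have
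$$
c_1\leq\langle1_{\Omega_0}|UM|^2\rangle\leq\big(|\Omega_0|/|I|\big)^{1/2}\langle|UM|^4\rangle^{1/2}.
$$
Hence $|\Omega_0|\geq c_2H$ by Lemma \ref{Lem:Upper}. On $\Omega_0$ we have $|UM|\geq\sqrt{c_1}$ and
$$
\big(|V_{1/3}|+|V_{2/3}|\big)^2\leq3|V_{1/3}|^2+\frac32|V_{2/3}|^2\leq\frac23|U|^2.
$$
Therefore, on this set,
\begin{equation}\label{Eq:Gap}
|M|\big(|U|-|V_{1/3}|-|V_{2/3}|\big)\geq c_3:=\sqrt{c_1}/6.
\end{equation}

We now remove three small sets from $\Omega_0$. By Lemma \ref{Lem:Upper} and Markov's inequality, we have $R_1|M|\leq C_1$ outside a set of measure at most $c_2H/4$, provided that $C_1$ is large. For the same reason, $\sum_{j\geq2}R_j|M|=o(1)$ outside a set of measure $o(H)$. Finally, the function $x\mapsto P_1(s_x)$ is bounded, and by Lemma \ref{Lem:MV} its moments converge to those of a fixed non-zero polynomial in finitely many of the $\omega(p)$. This polynomial is almost surely non-zero. Hence there is $\tau>0$, independent of $T$ and $H$, such that $|P_1(s_x)|\geq\tau$ outside a set of measure at most $c_2H/4$. Let $\Omega$ be what remains of $\Omega_0$, so that $|\Omega|\geq c_2H/4$.

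Let $x\in\Omega$. We have $M(x)\ll\sqrt y$, and each $P_j$ is bounded on the critical line. Thus \eqref{Eq:Off} shows that the terms $j\geq2$ contribute $o(1)/(1+\ell|x-x'|)$ to $M(x)B(x,x')$. Since $|P_1(s_x)|\geq\tau$, it follows from Lemma \ref{Lem:Explicit} and \eqref{Eq:Gap} that, for large $T$ and all $x'\in I$,
$$
|M(x)B(x,x)|\geq\frac{c_3}{2}|P_1(s_x)|\qquad\text{and}\qquad|M(x)B(x,x')|\ll\frac{|P_1(s_x)|}{1+\ell|x-x'|}.
$$
In particular $1/B(x,x)$ is bounded on $\Omega$, and the kernel $K(x,x'):=B(x,x')/B(x,x)$ satisfies
$$
K(x,x)=1,\qquad|K(x,x')|\leq\frac{C_2}{1+\ell|x-x'|}\qquad(x,x'\in\Omega).
$$
By the definition of $B$, this kernel has the form required in Proposition \ref{Pro:Key}, where $\mathcal Z$ is the set of distinct zeros of $F$ with $T<\gamma\leq T+H$ and $G(\rho)\neq0$. We conclude that
$$
N_{F,G}(T,H)\geq\frac{\ell|\Omega|}{2C_2^2}\geq\frac{\eta c_2}{8C_2^2}\,H\log T.\qedhere
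$$
\end{proof}

\end{document}
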